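\documentclass[12pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\curl}{curl}
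\DeclareMathOperator{\unp}{unp}

\begin{document}

\title[Finite index abelian Higgs fields]{Planarity and finitely many ends for abelian Higgs fields of finite Morse index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded stable solution of the self-dual abelian Higgs equations in $\R^3$ which stays away from the normal state is a planar vortex configuration. No energy growth is assumed. If the Morse index is $I<\infty$, the solution is either planar or has linear energy growth and at most $4I$ ends. As a consequence, on a closed three-manifold, a limit of critical points with bounded energy and index at most $I$ has at most $4I$ half-edges without a geodesic continuation. The proofs rest on a Lichnerowicz-type formula for the second variation and a virial estimate for the associated Dirac operator.
\end{abstract}

\maketitle

\subsection*{AI usage statement.}
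This paper was produced by a language model, starting from \cite{BGH}. It has not been refereed.

\section{Introduction}

The self-dual abelian Higgs model is a diffuse version of the area functional in codimension two. For a section $u$ of a Hermitian line bundle over a Riemannian manifold, and a unitary connection $\nabla$ with real curvature $F$, its energy is
\begin{equation}\label{eq:energy}
E_\eps=\frac12\int e_\eps,\qquad e_\eps\coloneqq|\nabla u|^2+\eps^2|F|^2+\eps^{-2}h^2,\qquad h\coloneqq\frac{1-|u|^2}{2}.
\end{equation}
Pigati and Stern \cite{PS} proved that critical points with bounded energy concentrate, as $\eps\to0$, on a stationary integral varifold. They asked what more can be said under a bound on the Morse index, that is, on the dimension of the spaces of compactly supported variations on which $\delta^2E_\eps$ is negative definite.

In dimension three, two answers were obtained recently for index zero. Badran \cite{B} showed that a stable solution in $\R^3$ with linear energy growth is planar. Here, with $\eps=1$ and $b=*F$, a solution is called \emph{planar} if after a rotation
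\begin{equation}\label{eq:planar}
\nabla_1u+i\nabla_2u=0,\qquad \nabla_3u=0,\qquad b=h\,e_3.
\end{equation}
Badran, Guaraco and Halavati \cite{BGH} then showed that limits of stable critical points on closed three-manifolds are unions of closed immersed geodesics.

The theory in codimension one goes further in two directions. First, the classification of stable Allen--Cahn solutions in $\R^3$, known under quadratic energy growth since \cite{AC}, holds with no growth assumption \cite{CFFFS,LLWWWW}; see \cite{OA} for higher dimensions. Second, in the plane a finite index implies finitely many ends \cite{WW}, and the index controls the junctions of min-max limits on surfaces \cite{Man}. We prove counterparts of all three statements in codimension two. We say that an entire solution is \emph{bounded} if $|u|\leq1$ and $F$ is bounded. It \emph{stays away from the normal state} $u\equiv0$ if
\begin{equation}\label{eq:H}
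\inf_{x\in\R^3}\int_{B_{R_0}(x)}|u|^2>0\qquad\text{for some }R_0>0.
\end{equation}

\begin{theoremA}
Let $(u,\nabla)$ be a bounded critical point of $E_1$ in $\R^3$ which satisfies \eqref{eq:H} and has Morse index $I<\infty$.
\begin{enumerate}
\item If $I=0$, then $(u,\nabla)$ is planar.
\item If $(u,\nabla)$ is not planar, then its energy grows linearly and
\begin{equation*}
N\coloneqq\lim_{R\to\infty}\frac1{2\pi R}\int_{B_R}e_1\leq4I.
\end{equation*}
\end{enumerate}
\end{theoremA}

Each half-line of a blow-down contributes one to $N$, so $N$ is the number of ends counted with multiplicity. Planar solutions are stable by Bogomolny's identity, so (1) is a characterisation. Condition \eqref{eq:H} does not restrict the growth of the energy. It is satisfied by the doubly periodic vortex lattices \cite{Br}, whose energy grows like $R^3$, beyond the reach of logarithmic cutoffs.

For a vertex $x$ of a geodesic network $V$, let $m_x(v)$ be the multiplicity of the half-edge leaving $x$ in the unit direction $v$. The number of \emph{unpaired} half-edges at $x$ is
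\begin{equation*}
\unp(V,x)\coloneqq\frac12\sum_v|m_x(v)-m_x(-v)|.
\end{equation*}
It vanishes exactly when $V$ is, near $x$, a sum of geodesics passing through $x$.

\begin{theoremB}
Let $(M^3,g)$ be closed and oriented. Let $(u_j,\nabla_j)$ be critical points of $E_{\eps_j}$, with $\eps_j\to0$, bounded energy and Morse index at most $I$. Then every limit network $V$ satisfies
\begin{equation*}
\sum_x\unp(V,x)\leq4I,
\end{equation*}
and at most $I$ terms of the sum are nonzero.
\end{theoremB}

For $I=0$ this recovers the geodesic limits of \cite{BGH} by a different argument. For $I=1$, the geodesics continue through every vertex except possibly one, where at most four half-edges are left over.

The test pairs of \cite{B,BGH}, like Micallef's for minimal surfaces \cite{Mi}, are built from translations. They move all vortices at once, and cutting them off costs too much when the vortices fill space. We use instead a family of variations rich enough to follow a single vortex line. It is parametrised by spinors $\Psi=(\psi,\lambda)$, on which acts a Dirac operator $\D$ of the kind introduced by Jackiw and Rossi \cite{JR}. For every solution we prove
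\begin{equation*}
\|\D\Psi\|_{L^2}^2\geq\big(\text{a sum of second variations}\big)+\cI[\psi],
\end{equation*}
where $\cI$ is an explicit nonnegative two-point interaction. This interaction is nondegenerate unless the solution is planar. For a stable solution that is not planar, duality then gives $L^2$ solutions of $\D\tau=f$ for compactly supported sources $f=(f_1,0)$.

The main estimate shows that this is impossible. At low energy, the current of a spinor flows along the vortex lines, and only in the direction of $b$. We prove that its turning is controlled by a power greater than one of the energy, so that it travels along asymptotically straight lines. An $L^2$ solution cannot send current to infinity, and the current cannot turn back. Hence $\tau$ decays faster than any power. This contradicts the existence of the bounded zero modes of $\D$ which supersymmetry attaches to any solution. With index $I$ there are $2I$ obstructions to solving $\D\tau=f$. Each outgoing end consumes one of them, which gives Theorem A(2).

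The use of the spinors generated by broken supersymmetry is standard in physics. The multipliers of Section~\ref{sec:entire} are in the tradition of Morawetz \cite{Mo} and Agmon--H\"ormander \cite{AH}. Testing a conserved current against functions of the direction is an idea we take from \cite{BGH}.

\begin{remark}
Some hypothesis like \eqref{eq:H} is needed: $u\equiv0$ with a constant field $|b|>1/2$ is stable and violates \eqref{eq:planar}. We do not decide whether \eqref{eq:H} can be weakened to $u\not\equiv0$, nor whether the bound $4I$ is attained. The analogous problems in dimension four are not treated here.
\end{remark}

\section{Preliminaries and the stability calculation}\label{sec:prelim}

Except in Section~\ref{sec:geometric}, we fix a solution as in Theorem A and write $e=e_1$ for its energy density. Constants, including those in $\lesssim$, may depend on the solution. In a unitary trivialisation, $\nabla=d-iA$ and $b=\curl A$. Set $p\coloneqq\nabla u\in\C^3$. The equations are
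\begin{equation}\label{eq:EL}
\nabla^*\nabla u=hu,\qquad \curl b=\Im(\bar up).
\end{equation}
In local Coulomb gauges all derivatives of the solution are uniformly bounded, so its translates subconverge smoothly up to gauge. The dot product on $\C^3$ is complex bilinear. We write $(\cdot,\cdot)$ for the Hermitian product of $L^2(\R^3)$, antilinear in the first entry, and $\|\cdot\|$ for its norm.

\subsection{The scalar Green operator}
Let $\cL\coloneqq-\Delta+|u|^2$, with heat kernel $k_s$. Since $0\leq|u|^2\leq1$, $k_s$ lies between $e^{-s}$ times the Euclidean heat kernel and that kernel itself. Duhamel's formula and \eqref{eq:H} give $1-e^{-\cL}1=\int_0^1e^{-s\cL}|u|^2\,ds\geq c>0$. Therefore
\begin{equation}\label{eq:heat}
\int k_s(x,y)\,dy\leq Ce^{-cs}.
\end{equation}
It follows that $\cL\geq c$ and that $\G\coloneqq\cL^{-1}$ has a positive symmetric kernel which decays exponentially in $|x-y|$. A bounded solution of $\cL f=g$, with $g$ bounded, equals $\G g$. The mean value inequality for supersolutions of $-\Delta+1$ gives
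\begin{equation}\label{eq:mean}
\int_{B_1(z)}\G(z',x)\,dz'\lesssim\G(z,x).
\end{equation}
We use the family of weighted norms
\begin{equation*}
\|\psi\|_z^2\coloneqq\int\G(z,x)|\psi(x)|^2\,dx .
\end{equation*}

\subsection{The Dirac operator}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and $\xi_1,\xi_2$ the standard basis of $\C^2$. Consider pairs $\Psi=(\psi,\lambda)$ of $\C^2$-valued fields, where $\psi$ is twisted by the line bundle and $\lambda$ is not. With $D\coloneqq-i\sigma\cdot\nabla$, define
\begin{equation*}
\D\Psi\coloneqq(D\psi+u\lambda,\ \bar u\psi-D\lambda).
\end{equation*}
This operator is symmetric, with principal part $-i\gamma\cdot\nabla$, where $\gamma_k\coloneqq\diag(\sigma_k,-\sigma_k)$. Thus
\begin{equation}\label{eq:current}
\partial_k(\Psi^\dagger\gamma_k\Psi')=i\big(\Psi^\dagger\D\Psi'-(\D\Psi)^\dagger\Psi'\big).
\end{equation}
All formulas are covariant under rotations of $\R^3$, lifted to $SU(2)$. Introduce the matrices
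\begin{equation*}
K\coloneqq-i\sigma\cdot p,\qquad H\coloneqq h-\sigma\cdot b,\qquad \widetilde H\coloneqq h+\sigma\cdot b,
\end{equation*}
and the operator $\cL'\coloneqq\nabla^*\nabla+|u|^2+h$. Since $D^2\psi=(\nabla^*\nabla-\sigma\cdot b)\psi$,
\begin{equation}\label{eq:square}
\D^2\Psi=\big(\cL'\psi-\widetilde H\psi+K\lambda,\ \cL\lambda+K^\dagger\psi\big).
\end{equation}

For a constant $\xi\in\C^2$, set $\sG\xi\coloneqq(K\xi,-H\xi)$. By \eqref{eq:EL},
\begin{equation*}
D(K\xi)=D^2(u\xi)=uH\xi,\qquad \bar uK\xi=(i\sigma\cdot\nabla h+\sigma\cdot\curl b)\xi=-D(H\xi).
\end{equation*}
Hence $\sG\xi$ is a bounded zero mode: $\D(\sG\xi)=0$. From \eqref{eq:square} and $K^\dagger K+KK^\dagger=2|p|^2$ we obtain
\begin{equation}\label{eq:HG}
H=\G(K^\dagger K),\qquad h=\G|p|^2,\qquad \widetilde H=\G(KK^\dagger).
\end{equation}
In particular $H,\widetilde H\geq0$, that is, $|b|\leq h$. If $p\equiv0$ the solution is the vacuum, which is planar. We assume from now on that $p\not\equiv0$, so $h>0$.

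Motivated by \eqref{eq:square}, for bounded $\psi$ we define $\mathcal P\psi\coloneqq(\psi^\sharp,\lambda^\sharp)$ by
\begin{equation*}
\lambda^\sharp\coloneqq-\G(K^\dagger\psi),\qquad \psi^\sharp\coloneqq(\cL')^{-1}(\widetilde H\psi-K\lambda^\sharp).
\end{equation*}
The operator $\mathcal P$ reproduces bounded zero modes; in particular $\mathcal P(K\xi)=\sG\xi$. For $\Psi\in C_c^\infty$, \eqref{eq:square} and the coercivity of $\cL$ and $\cL'$ give
\begin{equation}\label{eq:reproduce}
\|\Psi-\mathcal P\psi\|\lesssim\|\D\Psi\|.
\end{equation}

\begin{lemma}\label{lem:pointwise}
For every bounded $\psi$ and constant $\xi$, at every point $z$,
\begin{equation*}
|\xi^\dagger\lambda^\sharp|^2\leq(\xi^\dagger H\xi)\|\psi\|_z^2,\qquad |\xi^\dagger\psi^\sharp|^2\leq8(\xi^\dagger\widetilde H\xi)\|\psi\|_z^2.
\end{equation*}
In particular, $|\sG\xi|^2\lesssim h\,\xi^\dagger H\xi$ and $h^2\leq e\lesssim h^2$.
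\end{lemma}
\begin{proof}
The first bound is Cauchy--Schwarz together with \eqref{eq:HG}. It implies $|\lambda^\sharp|^2\leq2h\,\G|\psi|^2$. Let $\G'\coloneqq(\cL+h)^{-1}$. On nonnegative functions, $\G'\leq\G$ and $\G'h\G=\G-\G'\leq\G$. Kato's inequality gives
\begin{equation*}
|\xi^\dagger\psi^\sharp|\leq\G'\big(|\widetilde H\xi||\psi|\big)+\G'\big(|K^\dagger\xi||\lambda^\sharp|\big).
\end{equation*}
Since $|\widetilde H\xi|^2\leq2h\,\xi^\dagger\widetilde H\xi=2h\,\G|K^\dagger\xi|^2$, Cauchy--Schwarz bounds each term by $(2\xi^\dagger\widetilde H\xi)^{1/2}\|\psi\|_z$. For the last assertion, take $\psi=K\xi$, for which $\|\psi\|_z^2=\xi^\dagger H(z)\xi$.
\end{proof}

\subsection{Stability and spinorial test pairs}
As in \cite{B,BGH}, adding $\int(d^*\Phi+\Re(iu\bar\phi))^2$ to the second variation gives the gauge-corrected form
\begin{equation*}
\Q[\phi,\Phi]=\int|\nabla\phi|^2+(|u|^2-h)|\phi|^2+4\Re\big(i(\Phi\cdot p)\bar\phi\big)+|\nabla\Phi|^2+|u|^2|\Phi|^2,
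\end{equation*}
whose index is at most $I$. For a section $\phi\in C_c^\infty$, consider the $H^1$ pair
$\mathbf W(\phi)\coloneqq(\phi,-2\Im\G(\bar p\phi))$. Substitution gives
\begin{equation*}
\begin{split}
\mathcal R[\phi]&\coloneqq\tfrac12\big(\Q[\mathbf W(\phi)]+\Q[\mathbf W(i\phi)]\big)\\
&=\int\big(|\nabla\phi|^2+(|u|^2-h)|\phi|^2\big)-2\sum_k\big(\bar p_k\phi,\G(\bar p_k\phi)\big).
\end{split}
\end{equation*}
For a spinor $\psi$, define
\begin{equation*}
\Theta(x,y)\coloneqq K(y)\psi(x)+K(x)\psi(y),\qquad \cI[\psi]\coloneqq\frac12\iint\G(x,y)|\Theta(x,y)|^2\,dx\,dy.
\end{equation*}

\begin{proposition}\label{prop:lich}
For every $\Psi=(\psi,\lambda)\in C_c^\infty$,
\begin{equation}\label{eq:lich}
\|\D\Psi\|^2=\mathcal R[\psi_1]+\mathcal R[\psi_2]+\cI[\psi]+\big(\lambda-\lambda^\sharp,\cL(\lambda-\lambda^\sharp)\big).
\end{equation}
Consequently, there are smooth, exponentially decaying fields $g_1,\dots,g_{2I}$ such that
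\begin{equation}\label{eq:master}
\cI[\psi]\leq\|\D\Psi\|^2+\sum_{i=1}^{2I}|(g_i,\Psi)|^2.
\end{equation}
\end{proposition}
\begin{proof}
Use \eqref{eq:square} and complete the square in $\lambda$. What remains of $\|\D\Psi\|^2$, after subtracting the first two terms and the last term of \eqref{eq:lich}, is
\begin{equation*}
(\psi,H\psi)+2\sum_k\big(\bar p_k\psi,\G(\bar p_k\psi)\big)-\big(K^\dagger\psi,\G(K^\dagger\psi)\big).
\end{equation*}
Let primes denote evaluation at $y$. By \eqref{eq:HG}, this is the integral against $\G(x,y)$ of
\begin{equation*}
|K'\psi|^2+\Re\,\psi^\dagger\big(2p\cdot\bar p'-KK'^\dagger\big)\psi'.
\end{equation*}
The Clifford relation gives $2p\cdot\bar p'-KK'^\dagger=K'^\dagger K$. Symmetrising in $x$ and $y$, we obtain $\frac12|K'\psi+K\psi'|^2$. This proves \eqref{eq:lich}.

Choose a $\Q$-orthogonal basis $\mathbf X_1,\dots,\mathbf X_{I'}\in C_c^\infty$ of a maximal negative subspace, with $\Q[\mathbf X_i]=-1$ and $I'\leq I$. Then $\Q[\mathbf X]\geq-\sum_i\Q(\mathbf X_i,\mathbf X)^2$ for all $H^1$ pairs. The real-linear functional $\phi\mapsto\Q(\mathbf X_i,\mathbf W(\phi))$ has the form $\Re(\tilde g_i,\phi)$. Here $\tilde g_i$ is smooth and decays exponentially, because the kernel of $\G$ does. Hence $\mathcal R[\phi]\geq-\frac12\sum_i|(\tilde g_i,\phi)|^2$. Applying this to $\psi_1$ and $\psi_2$ gives \eqref{eq:master}.
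\end{proof}

The degeneracy of $\Theta$ is an algebraic matter.

\begin{lemma}\label{lem:algebra}
Let $\mathcal H$ be an $L^2$ space, let $p\in\mathcal H^3$ and $\psi\in\mathcal H^2$, and define $K$ and $\Theta\in(\mathcal H\otimes\mathcal H)^2$ as above. If $p(x)\cdot p(y)\equiv0$, then $K\xi\equiv0$ for some constant $\xi\neq0$. Otherwise $\|\psi\|_{\mathcal H}\leq C\|\Theta\|_{\mathcal H\otimes\mathcal H}$, where $C$ is locally uniform in the Gram matrix of $p$.
\end{lemma}
\begin{proof}
In the first case the values of $p$ span an isotropic subspace of $\C^3$. This is contained in a line $\C a$ with $a\cdot a=0$, and $\det(\sigma\cdot a)=0$. In the second case, only five vectors of $\mathcal H$ are involved, so by compactness it suffices to show that $\Theta=0$ implies $\psi=0$. In the symmetric algebra of their span, $\Theta=0$ reads $K\psi=0$. Multiplying by $K$ gives $(p\cdot p)\psi=0$. This algebra is an integral domain and $p\cdot p\neq0$ in it, so $\psi=0$.
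\end{proof}

If $K\xi\equiv0$, then $H\xi\equiv0$ by \eqref{eq:HG}. After rotating $\xi$ to $\xi_1$, these two equations are exactly \eqref{eq:planar}. Thus, if the solution is \emph{not planar}, Lemma~\ref{lem:algebra} applies with $\mathcal H=L^2(B_R)$ for all large $R$, and
\begin{equation}\label{eq:hardy}
\int_{B_R}|\psi|^2\leq C_R\,\cI[\psi].
\end{equation}

\section{Entire solutions of finite index}\label{sec:entire}

Let $\nu\coloneqq b/|b|$, with any measurable unit extension to $\{b=0\}$. The next proposition says that, far from a given finite set, the density $|\tau|^2$ of a zero mode is almost transported by straight-line motion in the direction $\nu$. We first derive Theorems A and B from it. Its proof occupies Section~\ref{sec:turning}.

\begin{proposition}[Virial estimate]\label{prop:virial}
Let $Y\subset\R^3$ be a finite set containing the origin, and set $d\coloneqq1+\dist(\cdot,Y)$. Let $\Phi(x,v)$, defined on $\R^3\times\overline B_1$, be Lipschitz in $x$ and smooth in $v$. Assume that
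\begin{equation*}
\Lambda_\Phi(x)\coloneqq\sup_{B_{d(x)/2}(x)\times\overline B_1}\big(|\Phi|+|\partial_v\Phi|+|\partial_v^2\Phi|+d|\nabla_x\Phi|+d|\nabla_x\partial_v\Phi|\big)
\end{equation*}
is bounded. If $\tau\in L^2$ is smooth and $\D\tau\in L^2$, then
\begin{equation*}
\left|\int|\tau|^2\,\nu\cdot\nabla_x\Phi(x,\nu)\right|\leq C\int\Lambda_\Phi\big(|\tau||\D\tau|+d^{2/3}|\D\tau|^2+d^{-4/3}|\tau|^2\big),
\end{equation*}
with $C$ independent of $Y$, $\Phi$ and $\tau$.
\end{proposition}

What matters is that the exponent $4/3$ exceeds one. Throughout this section we assume that the solution is not planar. We write $\hat x=x/|x|$.

\subsection{Decay and solvability}

\begin{lemma}\label{lem:decay}
If $\tau\in L^2$ is smooth and $\D\tau$ decays exponentially, then $\int|x|^s|\tau|^2<\infty$ for every $s\geq0$.
\end{lemma}
\begin{proof}
Take $Y=\{0\}$ and $\Phi=\min\{|x|,r\}^{s+1}\,v\cdot\hat x$, with $r\geq1$. Then $\nu\cdot\nabla_x\Phi(x,\nu)$ is nonnegative, and at least $|x|^s$ in $B_r$. Moreover $\Lambda_\Phi\lesssim d^{s+1}$, uniformly in $r$. Letting $r\to\infty$ gives
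\begin{equation*}
\int|x|^s|\tau|^2\leq C_s+C_s\int d^{s-1/3}|\tau|^2 .
\end{equation*}
Induction on $s\in\frac13\mathbf N$ concludes the proof.
\end{proof}

For general $Y$, $y\in Y$ and $r\geq1$, the choice $\Phi=v\cdot(x-y)/\max\{|x-y|,r\}$ gives
\begin{equation}\label{eq:morawetz}
\int_{B_r(y)}|\tau|^2\lesssim\int\min\{r,1+|x-y|\}\big(|\tau||\D\tau|+d^{2/3}|\D\tau|^2+d^{-4/3}|\tau|^2\big).
\end{equation}
The natural norm for this estimate is
\begin{equation*}
\|\tau\|_Y^2\coloneqq\max_{y\in Y}\,\sup_{r\geq1}\frac1r\int_{B_r(y)}|\tau|^2 .
\end{equation*}
A dyadic decomposition shows that, for $L\geq1$,
\begin{equation}\label{eq:tail}
\int_{\{d>L\}}d^{-4/3}|\tau|^2\lesssim\#Y\,L^{-1/3}\|\tau\|_Y^2.
\end{equation}

Let $W$ be the complex span of $g_1,\dots,g_{2I}$, and let $\mathcal N\coloneqq\{\tau\in L^2:\D\tau\in W\}$. This is a closed subspace, and Lemma~\ref{lem:decay} applies to its elements. By a \emph{source} we mean a field $f=(f_1,0)\in C_c^\infty$. For every source, \eqref{eq:master} and \eqref{eq:hardy} give
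\begin{equation*}
|(f,\Psi)|^2\leq C_f\Big(\|\D\Psi\|^2+\sum_i|(g_i,\Psi)|^2\Big)\qquad\text{for all }\Psi\in C_c^\infty.
\end{equation*}
By the Riesz representation theorem, there are $\tau(f)\in L^2$ and $g(f)\in W$ with
\begin{equation}\label{eq:solve}
\D\tau(f)=f+g(f),\qquad \tau(f)\perp\mathcal N.
\end{equation}
They are unique, smooth, and linear in $f$. By Lemma~\ref{lem:decay}, $\tau(f)\in L^1$, so we may pair \eqref{eq:solve} with the bounded zero modes:
\begin{equation}\label{eq:pairing}
(f,\sG\xi)=-(g(f),\sG\xi).
\end{equation}

\begin{proof}[Proof of Theorem A(1)]
Suppose that $I=0$ and the solution is not planar. Then $W=0$, so \eqref{eq:pairing} says that $K\xi$ is orthogonal to every test function. Hence $p\equiv0$, a contradiction.
\end{proof}

\subsection{Linear energy growth}

\begin{lemma}\label{lem:compact}
Let $Y_k=\{0,y_k^1,\dots,y_k^\ell\}$ be sets whose points have diverging mutual distances, with $\ell\geq0$ fixed. Let $f_k$ be sources and $\tau_k=\tau(f_k)$. Assume that
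\begin{equation*}
\|\tau_k\|_{Y_k}\leq1,\qquad\int|\tau_k||f_k|+d_k^{2/3}|f_k|^2\longrightarrow0,
\end{equation*}
and that $\int_{B_L(y_k^i)}|\tau_k|^2\to0$ for all $L$ and $1\leq i\leq\ell$. Then $\|\tau_k\|_{Y_k}\to0$.
\end{lemma}
\begin{proof}
Testing \eqref{eq:solve} against finitely many fixed functions shows that $g(f_k)$ is bounded in $W$. Along a subsequence, $g(f_k)\to g$ and, by ellipticity, $\tau_k\to\tau$ in $L^2_{\rm loc}$, with $\D\tau=g$. Pass to the limit in \eqref{eq:morawetz} with $y=0$. By \eqref{eq:tail} and the assumption near the points $y_k^i$, we get
\begin{equation*}
\int_{B_r}|\tau|^2\leq C+C\int\min\{r,1+|x|\}(1+|x|)^{-4/3}|\tau|^2 .
\end{equation*}
If the left-hand side is $O(r^\beta)$ with $0<\beta\leq1$, this improves it to $O(1+r^{\beta-1/4})$. Starting from $\beta=1$, we find that $\tau\in L^2$, so $\tau\in\mathcal N$. Since $\tau$ decays rapidly and $\|\tau_k\|_{Y_k}\leq1$, we have $\|\tau\|^2=\lim(\tau_k,\tau)=0$. Thus $\tau=0$ and $g=0$. Now \eqref{eq:morawetz} and \eqref{eq:tail} give $\limsup\|\tau_k\|_{Y_k}^2\lesssim L^{-1/3}$ for every $L$.
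\end{proof}

For sources supported in $B_{2R}$, $R\geq1$, we claim that
\begin{equation}\label{eq:resolvent}
\|\tau(f)\|_{\{0\}}+\|g(f)\|\lesssim R^{1/2}\|f\|.
\end{equation}
If the bound on $\tau(f)$ failed, there would be sources with $\|\tau(f_k)\|_{\{0\}}=1$ and $R_k^{1/2}\|f_k\|\to0$. This contradicts Lemma~\ref{lem:compact} with $\ell=0$. The bound on $g(f)$ follows by testing \eqref{eq:solve} against fixed functions.

Take $f=(\chi_RK\xi,0)$, where $0\leq\chi_R\leq1$ is supported in $B_{2R}$ and equals one on $B_R$. By \eqref{eq:pairing} and \eqref{eq:resolvent},
\begin{equation*}
\int\chi_R|K\xi|^2\lesssim R^{1/2}\Big(\int\chi_R|K\xi|^2\Big)^{1/2}.
\end{equation*}
Hence $\int_{B_R}|p|^2\lesssim R$. Since $h=\G|p|^2$ and $e\lesssim h^2$, we conclude that
\begin{equation}\label{eq:linear}
\int_{B_R}e\lesssim\int_{B_R}h\lesssim R.
\end{equation}

\subsection{The number of ends}
We use two classical facts about finite energy solutions in the plane. First, they solve the vortex equations for one of the two orientations, $h$ tends to zero at infinity, and $\int e=2\pi N'$, where $N'$ is the number of zeros \cite{T}. Second, the linearised vortex equations with the background gauge condition form a Fredholm operator whose kernel has complex dimension $N'$ \cite{W,St}.

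In our notation the second fact reads as follows. On a solution of \eqref{eq:planar} with $1\leq N'<\infty$ zeros, in a gauge invariant along $e_3$, write $\D=-i\gamma_3\partial_3+\D_\perp$. The operator $\D_\perp$ anticommutes with $\gamma_3$, so $\D^2=-\partial_3^2+\D_\perp^2$. Its restriction to $\{\gamma_3=1\}$ is the linearised operator just mentioned, and by \eqref{eq:square} it has no kernel in $\{\gamma_3=-1\}$. Thus $0$ is an isolated eigenvalue of $\D_\perp$ on $L^2(\R^2)$, of multiplicity $N'$, and $\gamma_3=1$ on its eigenspace. We denote the orthogonal projection onto this eigenspace by $\Pi$.

\begin{proof}[Proof of Theorem A(2)]
\emph{Step 1: the vortices on a large sphere.} The monotonicity identity \cite[Section 4]{PS} is
\begin{equation*}
\frac d{dR}\Big(\frac1R\int_{B_R}e\Big)=\frac2R\int_{\partial B_R}\big(|\nabla_{\hat x}u|^2+|\iota_{\hat x}F|^2\big)+\frac2{R^2}\int_{B_R}\big(h^2-|b|^2\big)\geq0.
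\end{equation*}
By \eqref{eq:linear}, $N$ exists and is finite. Moreover $\int_{\partial B_R}e\geq2\pi N-o(1)$, and the radial terms have integral $o(R)$ over $B_R$. Write $\Sigma_k(L)\coloneqq\{\,||x|-R_k|<L\}$. By averaging, we can choose $R_k,L_k\to\infty$ such that
\begin{equation*}
\int_{\Sigma_k(1)}h\leq C,\qquad\int_{\Sigma_k(L_k)}\big(|\nabla_{\hat x}u|^2+|\iota_{\hat x}F|^2\big)\longrightarrow0.
\end{equation*}
Suppose that $y_k\in\partial B_{R_k}$ and $\hat y_k\to a$. Any limit of the solutions centred at $y_k$ is invariant along $a$ and has finite energy on $a^\perp$. It is therefore planar, with $b=\pm ha$.

Passing to subsequences, choose a maximal family of such sequences $y_k^i$, with diverging mutual distances, whose limits have $N_i\geq1$ zeros. The family is finite because the energy in $\Sigma_k(1)$ is bounded. By maximality, $h$ is uniformly small on the part of $\Sigma_k(1)$ far from the points $y_k^i$. Since $e\lesssim h^2$ and $\int_{\Sigma_k(1)}h\leq C$, no energy remains there. Hence $N\leq\sum_iN_i$.

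Call $i$ \emph{outgoing} if its limit has $b=ha_i$, where $a_i=\lim\hat y_k^i$. The symmetry $(u,A)\mapsto(\bar u,-A)$ reverses $b$ and preserves the index. It therefore suffices to prove that $\sum_{i\ \rm outgoing}N_i\leq2I$. Suppose otherwise. From now on we keep only the outgoing indices, and $Y_k$ consists of the origin and the corresponding points $y_k^i$.

\emph{Step 2: the sources.} On the $i$th limit, with $a_i$ rotated to $e_3$, the map $f\mapsto\int\Pi f\,dx_3$ sends sources onto $\ker\D_\perp$. Indeed, an element $(\psi,\lambda)$ of the kernel orthogonal to the image has $\psi=0$, hence $u\lambda=0$, hence $\lambda=0$. Fix an $N_i$-dimensional space $\mathcal F_i$ of sources on which this map is bijective.

Transplant $\mathcal F_i$ to $y_k^i$, using the gauges in which the solutions converge. Since $\dim\bigoplus\mathcal F_i>\dim W$, there is a nonzero $f_k\in\bigoplus\mathcal F_i$ with $g(f_k)=0$. Thus $\tau_k\coloneqq\tau(f_k)$ satisfies $\D\tau_k=f_k$. Normalise so that
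\begin{equation}\label{eq:normalise}
\|f_k\|+\|\tau_k\|_{Y_k}=1.
\end{equation}
Along a subsequence, $f_k$ and $\tau_k$ converge smoothly near $y_k^i$ to fields $f^i\in\mathcal F_i$ and $\tau^i$ on the $i$th limit. They satisfy $\D\tau^i=f^i$ and $\int_{B_r}|\tau^i|^2\leq r$ for $r\geq1$.

\emph{Step 3: no current leaves the ball.} Fix a smooth nondecreasing $\chi$ which vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. With $z=x-y_k^i$ and $a=\hat y_k^i$, consider
\begin{equation*}
\Phi(x,v)\coloneqq\chi(8v\cdot a-5)\,\chi(z\cdot a/r)\,\chi(4\hat z\cdot a).
\end{equation*}
Where the first factor is nonzero, $v\cdot a\geq3/4$. The last factor varies only where $1/4\leq\hat z\cdot a\leq1/2$, and there
\begin{equation*}
v\cdot\nabla(\hat z\cdot a)=|z|^{-1}\big(v\cdot a-(v\cdot\hat z)(\hat z\cdot a)\big)>0.
\end{equation*}
So each factor is nondecreasing in the direction $v$. Also $\Lambda_\Phi\lesssim1$. Since $Y_k\subset\overline B_{R_k}\subset\{z\cdot a\leq0\}$, the function $\Lambda_\Phi$ vanishes unless $d_k\gtrsim r$. For large $r$ it therefore vanishes on the support of $f_k$.

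Apply Proposition~\ref{prop:virial} and \eqref{eq:tail}, and let $k\to\infty$. Near $y_k^i$ we have $\nu\to a_i$ locally uniformly. Hence, for each $L$ and all large $r$,
\begin{equation}\label{eq:forward}
\frac1r\int_{\{x_1^2+x_2^2<L^2\}}\chi'(x_3/r)\,|\tau^i|^2\lesssim r^{-1/3}.
\end{equation}

\emph{Step 4: the flux balance.} On the $i$th limit, $\D^2\geq c>0$ on the range of $1-\Pi$. So there is $\tau'\in L^2$ in this range with $\D\tau'=(1-\Pi)f^i$. The field $\tau''\coloneqq-i\int_{x_3}^\infty\Pi f^i\,ds$ solves $\D\tau''=\Pi f^i$ and vanishes for large $x_3$.

The difference $\tau'''\coloneqq\tau^i-\tau'-\tau''$ is a zero mode whose mass grows at most linearly. For a standard cutoff $\zeta_r$ of $B_r$,
\begin{equation*}
\|\partial_3(\zeta_r\tau''')\|\leq\|\D(\zeta_r\tau''')\|\lesssim r^{-1/2}.
\end{equation*}
Thus $\tau'''$ is independent of $x_3$, and \eqref{eq:forward} forces $\tau'''=0$. Since $(\D\tau',\tau')$ is real,
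\begin{equation*}
\Im(f^i,\tau^i)=\Im(-i\partial_3\tau'',\tau'')=-\frac12\Big\|\int\Pi f^i\,dx_3\Big\|_{L^2(\R^2)}^2.
\end{equation*}
On the other hand, $\Im(f_k,\tau_k)=\Im(\D\tau_k,\tau_k)=0$. Summing over $i$, we find that every $f^i$ vanishes, and then so does every $\tau^i=\tau'+\tau''$. Lemma~\ref{lem:compact} gives $\|\tau_k\|_{Y_k}\to0$, contradicting \eqref{eq:normalise}.
\end{proof}

\section{Geometric consequences}\label{sec:geometric}

Fix a sequence as in Theorem B. We use the following results of \cite[Sections 4--6]{PS}.
\begin{enumerate}
\item The measures $e_{\eps_j}\,d\mathrm{vol}_g$ subconverge to $2\pi\|V\|$, where $V$ is a stationary integral varifold, hence a locally finite geodesic network \cite{AA}. The divergence-free stress-energy tensors $T_{\eps_j}$ converge to $2\pi\|V\|$ times the tangent projection.
\item The ratios $\vartheta_j(x,r)\coloneqq(2\pi r)^{-1}\int_{B_r(x)}e_{\eps_j}$ are nondecreasing in $r$, up to errors that vanish with the larger radius.
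\item For some $\beta>0$, the sets $Z_j\coloneqq\{|u_j|^2\leq1-\beta\}$ converge to the support of $V$, and $e_{\eps_j}\leq C\eps_j^{-2}\exp(-c\dist(\cdot,Z_j)/\eps_j)+C\eps_j$.
\end{enumerate}
By a \emph{blow-up} we mean the dilation of a subsequence, in normal coordinates, from scales $t_j\to0$ with $\eps_j/t_j\to0$. The estimates above are inherited by blow-ups, and the compactness argument is local (see \cite[Section 2]{BGH} and \cite[Section 4]{DHP}). So blow-ups subconverge in the same sense to networks in $\R^3$.

\begin{proof}[Proof of Theorem B]
We prove the following claim: \emph{if a blow-up has index at most $J$ in $B_1$ and converges to a cone $\mathbf C$, then $\unp(\mathbf C,0)\leq4J$.}

The claim implies the theorem. Around finitely many vertices of $V$, choose disjoint balls. Along a subsequence the indices in these balls are constants $J_x$, and $\sum J_x\leq I$. A diagonal argument realises the tangent cone at $x$ as the limit of a blow-up inside the corresponding ball. Hence $\unp(V,x)\leq4J_x$, which gives both assertions.

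We argue by induction on the number $k$ of rays of $\mathbf C$, counted with multiplicity. If $\mathbf C$ is a multiple of a line, as it is for $k=2$, there is nothing to prove. Assume it is not. By the balancing condition, every ray then has multiplicity less than $k/2$.

We keep the notation $\eps_j,\vartheta_j,Z_j$ for the blow-up. Let $r_j$ be the least radius for which $\vartheta_j(x_j,r_j)\geq k-\frac12$ at some $x_j\in\overline B_{1/2}$. Then $r_j\to0$, and $r_j\gtrsim\eps_j$ by (3). Also $x_j\to0$, because the limiting ratios are at most $k-1$ at small scales around any other point. We centre coordinates at $x_j$. Call a sequence of scales \emph{intermediate} if $r_j\ll\rho_j\leq1/4$. At such scales, any limit has ratios between $k-\frac12$ and $k$ at all radii. By integrality and monotonicity it is a cone with $k$ rays.

\emph{Step 1: all these cones equal $\mathbf C$.} Among them choose one, $\mathbf C^*$, with the largest number of distinct rays. Pass to a subsequence along which it is the limit at scales $\rho_j$, and let $v_i$ and $m_i$ be its directions and multiplicities. Let $\rho_j'$ be any other intermediate sequence. Fix a metric for weak convergence of measures and a small $\delta>0$. Moving from $\rho_j$ towards $\rho_j'$, let $s_j$ be the last scale up to which the rescaled energy measures stay within distance $\delta$ of $2\pi\|\mathbf C^*\|$.

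Any limit at scales between $\rho_j$ and $s_j$ has total multiplicity $m_i$ near $v_i$, and no other rays. By maximality it has exactly one ray near each $v_i$. So, in the corresponding annulus, $Z_j$ lies in thin cones around the $v_i$. Let $\varphi_i$ be a cutoff on the sphere which equals one near the $i$th cone and vanishes near the others. Let $\zeta$ be a radial cutoff. Test $\div T_{\eps_j}=0$ against constant vectors multiplied by
\begin{equation*}
\varphi_i(\hat x)\big(\zeta(|x|/s_j)-\zeta(|x|/\rho_j)\big).
\end{equation*}
The terms containing $\nabla\varphi_i$ tend to zero by (3), since there $\dist(x,Z_j)\gtrsim|x|\gg\eps_j$. The Christoffel terms also tend to zero. What remains says that the ray near $v_i$ at scale $s_j$ has direction $v_i$. So the limit at scale $s_j$ is $\mathbf C^*$, which forces $s_j=\rho_j'$ for large $j$. Taking $\rho_j'=1/4$ shows that $\mathbf C^*=\mathbf C$.

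By a diagonal argument, every blow-down of a limit taken at scale $r_j$ is therefore $\mathbf C$.

\emph{Step 2: the case $r_j\lesssim\eps_j$.} At scale $\eps_j$ the fields subconverge to a bounded entire solution of index at most $J$. By (2), it satisfies $\int_{B_r(x)}e\leq2\pi kr$ for all $x$ and $r$. This implies \eqref{eq:H}, since $e\geq1/16$ where $|u|^2\leq1/2$. Its blow-down $\mathbf C$ is not a line, so it is not planar. Theorem A gives $\unp(\mathbf C,0)\leq k\leq4J$.

\emph{Step 3: the case $r_j/\eps_j\to\infty$.} At scale $r_j$ we obtain a network $V'$ in $\R^3$. By the minimality of $r_j$, each of its vertices has at most $k-1$ rays. The inductive hypothesis, applied in disjoint balls as above, gives $\sum_x\unp(V',x)\leq4J$. Let $\mathbf t$ be a unit tangent of $V'$ and $a$ a continuous odd function on the sphere. Integration along the edges gives
\begin{equation*}
\int a(\mathbf t)\,\mathbf t\cdot\nabla\big(\zeta(|x|/R)\big)\,d\|V'\|=-\sum_x\zeta(|x|/R)\sum_vm_x(v)a(v).
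\end{equation*}
As $R\to\infty$, the left-hand side converges to $-\sum_im_ia(v_i)$. Taking the supremum over odd $a$ with $|a|\leq1$, we obtain $\unp(\mathbf C,0)\leq\sum_x\unp(V',x)\leq4J$.
\end{proof}

\section{The turning estimate}\label{sec:turning}

It remains to prove Proposition~\ref{prop:virial}. We return to the setting of Section~\ref{sec:prelim} and set
\begin{equation*}
w\coloneqq h-|b|,\qquad\omega\coloneqq(w/h)^{1/2}\in[0,1].
\end{equation*}
Pointwise computations at $z$ are made in an \emph{adapted frame}: a constant frame with $e_3=\nu(z)$. Then
\begin{equation*}
H(z)=\diag(w,2h-w),\qquad\widetilde H(z)=\diag(2h-w,w).
\end{equation*}
Let $\Psi^-\coloneqq(\psi_2,\lambda_1)$ be the component of $\Psi$ in $\{\gamma_3=-1\}$. The matrices $\gamma_1,\gamma_2$ and the zeroth-order part of $\D$ exchange the two eigenspaces of $\gamma_3$. In particular,
\begin{equation}\label{eq:transverse}
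|\Psi^\dagger\gamma_k\Psi'|\leq|\Psi^-||\Psi'|+|\Psi||\Psi'^-|\qquad(k=1,2).
\end{equation}
Lemma~\ref{lem:pointwise} gives, at $z$,
\begin{equation}\label{eq:chiral}
|\mathcal P\psi|\lesssim h^{1/2}\|\psi\|_z,\qquad|(\mathcal P\psi)^-|\lesssim\omega\,h^{1/2}\|\psi\|_z.
\end{equation}

\subsection{The background currents}
Regard $\sG$ as a $4\times2$ matrix with columns $\sG_i\coloneqq\sG\xi_i$. Define a real vector field $q$ and a real tensor $T$ by
\begin{equation}\label{eq:qT}
\sG^\dagger\sG=e-\sigma\cdot q,\qquad \sG^\dagger\gamma_k\sG=q_k-T_{kl}\sigma_l.
\end{equation}
The same $q$ appears in both formulas because
\begin{equation*}
\tr(\sG^\dagger\gamma_k\sG)=\tr\sigma_k(KK^\dagger-H^2),\qquad KK^\dagger-H^2=2|p|^2-\sG^\dagger\sG.
\end{equation*}
By \eqref{eq:current}, $\partial_kq_k=0$ and $\partial_kT_{kl}=0$. (These are the Jacobian and the stress-energy tensor.) Set
\begin{equation*}
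n\coloneqq q/e,\qquad U_{kl}\coloneqq q_kn_l-T_{kl}.
\end{equation*}
Then $n$ is smooth, $|n|\leq1$, and
\begin{equation}\label{eq:divU}
q\cdot\nabla n_l=\partial_kU_{kl}.
\end{equation}

\begin{lemma}\label{lem:background}
At every point, in an adapted frame,
\begin{equation}\label{eq:columns}
|\sG_2|\lesssim h,\qquad|\sG_2^-|+|\sG_1|\lesssim h\omega,\qquad|\sG_1^-|\lesssim h\omega^2,
\end{equation}
and
\begin{equation*}
|n-\nu|+|\nabla n|\lesssim\omega,\qquad|\partial_3n|\lesssim\omega^2,\qquad|U|+|q\cdot\nabla n|\lesssim h^2\omega^2.
\end{equation*}
\end{lemma}
\begin{proof}
For constant $\xi$, the function $w_\xi\coloneqq\xi^\dagger H\xi\geq0$ satisfies $\cL w_\xi=|K\xi|^2\lesssim w_\xi$, by Lemma~\ref{lem:pointwise}. Harnack's inequality therefore holds for $w_\xi$ and for $h$ on balls of radius two. Fix $z$, and let $h$ and $\omega$ denote their values at $z$. On $B_2(z)$,
\begin{equation*}
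\xi_1^\dagger H\xi_1=\xi_2^\dagger\widetilde H\xi_2\lesssim h\omega^2 .
\end{equation*}
Let $\Psi=(\psi,\lambda)$ be $\sG_1$ or $\sG_2$, and set $S=h\omega$ or $S=h$ respectively. Lemma~\ref{lem:pointwise} gives $|\Psi|\lesssim S$ and $|\Psi^-|\lesssim\omega S$ on $B_2(z)$. This proves \eqref{eq:columns}.

On the same ball, $|K^\dagger\xi_2|=|K\xi_1|\lesssim\omega$ and $|\widetilde H\xi_2|\lesssim\omega$. By \eqref{eq:square},
\begin{equation*}
\cL\lambda_1=-(K\xi_1)^\dagger\psi,\qquad\cL'\psi_2=(\widetilde H\xi_2)^\dagger\psi-(K^\dagger\xi_2)^\dagger\lambda,
\end{equation*}
and both right-hand sides are $O(\omega S)$. Interior gradient estimates give $|\nabla\Psi|\lesssim S$ and $|\nabla\Psi^-|\lesssim\omega S$ at $z$. The equation $\D\Psi=0$ expresses $\nabla_3(\Psi-\Psi^-)$ linearly in terms of $\Psi^-$ and $\nabla\Psi^-$. Hence $|\nabla_3\Psi|\lesssim\omega S$.

By \eqref{eq:qT},
\begin{equation*}
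2e=|\sG_1|^2+|\sG_2|^2,\qquad 1-n_3=\frac{|\sG_1|^2}e,\qquad n_1-in_2=-\frac{\sG_1^\dagger\sG_2}e.
\end{equation*}
Since $e$ is comparable to $h^2$, the bounds on $n$, $\nabla n$ and $\partial_3n$ follow. So does the bound on $q\cdot\nabla n=e\,n\cdot\nabla n$.

Finally, $U_{kl}\sigma_l=\sG^\dagger(\gamma_k-n_k)\sG$. For $k=3$, its entries are $O(h^2\omega^2)$ because $1-n_3\lesssim\omega^2$ and $|\sG_i^-|\lesssim h\omega$. For $k=1,2$, the entries of its first row are $O(h^2\omega^2)$ by \eqref{eq:transverse} and \eqref{eq:columns}. The first row determines the matrix, which is Hermitian and traceless.
\end{proof}

\subsection{Coercivity of the interaction}
Given $\psi\in C_c^\infty$, define two functions on $\R^3$ by
\begin{equation*}
\mu(z)\coloneqq h(z)^{1/2}\|\psi\|_z,\qquad\theta(z)^2\coloneqq\iint\G(z,x)\G(z,y)|\Theta(x,y)|^2\,dx\,dy.
\end{equation*}
Note that $\theta\lesssim\mu$. The next lemma says that, where $\theta$ is small, the background is nearly planar. Moreover, either it is so to a higher order, or $\psi$ is close to a constant multiple of $K\xi_2$.

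\begin{lemma}\label{lem:coercive}
For each $z$, in an adapted frame, there is $c\in\C$ with the following property. Write $\psi=cK\xi_2+\hat\psi$ and $s\coloneqq h(z)^{1/2}\|\hat\psi\|_z$. Then, at $z$,
\begin{equation*}
|c|h+s\lesssim\mu,\qquad\omega s+\omega^2\mu\lesssim\theta.
\end{equation*}
\end{lemma}
\begin{proof}
We work in $\mathcal H=L^2(\G(z,\cdot))$, where the Gram matrix of the columns of $K$ is $H(z)$. In this proof norms and products are those of $\mathcal H$.

Suppose first that $w\geq h/100$, and take $c=0$. The Gram matrix of $h^{-1/2}p$ ranges in a compact set, on which $h^{-1}H$ is invertible. Lemma~\ref{lem:algebra} gives $\mu\lesssim\theta$, as required.

Suppose now that $w<h/100$, and write $K=\begin{psmallmatrix}\beta&\alpha\\ \kappa&-\beta\end{psmallmatrix}$. The form of $H(z)$ says that
\begin{equation*}
\|\beta\|^2+\|\kappa\|^2=w,\qquad\|\alpha\|^2+\|\beta\|^2=2h-w,\qquad(\beta,\alpha)=(\kappa,\beta).
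\end{equation*}
Thus $h\leq\|\alpha\|^2\leq2h$ and $|(\beta,\alpha)|\leq\frac1{10}\|\alpha\|\|\beta\|$. Choose $c$ so that $\hat\psi_1\perp\alpha$. Then $|c|h+s\lesssim\mu$. Write $f\odot g\coloneqq f\otimes g+g\otimes f$, whose norm is comparable to $\|f\|\|g\|$. The two components of $\Theta$ are
\begin{equation*}
\Theta_1=\beta\odot\hat\psi_1+\alpha\odot\hat\psi_2,\qquad\Theta_2=\kappa\odot\psi_1+c\,\beta\odot\beta-\beta\odot\hat\psi_2 .
\end{equation*}
Projecting both factors of $\Theta_1$ onto $\alpha^\perp$ gives $\|\beta\|\|\hat\psi_1\|\lesssim\theta$. It follows that $\|\alpha\|\|\hat\psi_2\|\lesssim\theta$, and then
\begin{equation}\label{eq:theta2}
\|\kappa\odot\psi_1+c\,\beta\odot\beta\|\lesssim\theta.
\end{equation}

We claim that $|c|\|\beta\|^2\lesssim\theta$. If $\|\hat\psi_1\|\geq|c|\|\alpha\|$, this follows from $|c|\|\beta\|^2\leq\|\hat\psi_1\|\|\beta\|$. Otherwise $\psi_1=c\alpha+\hat\psi_1$ satisfies
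\begin{equation*}
|(\psi_1,\beta)|\leq\big(\tfrac1{10}+\tfrac1{\sqrt2}\big)\|\psi_1\|\|\beta\|,
\end{equation*}
and the claim follows by projecting both factors in \eqref{eq:theta2} onto $\psi_1^\perp$.

Now \eqref{eq:theta2} gives $\|\kappa\|\big(|c|\|\alpha\|+\|\hat\psi_1\|\big)\lesssim\theta$. Altogether, $w^{1/2}\|\hat\psi\|+|c|w\lesssim\theta$. Since $\mu\lesssim|c|h+s$, this is the assertion.
\end{proof}

\subsection{The current of a low-energy spinor}
The current of $\Psi$ is the vector field $j[\Psi]\coloneqq\Psi^\dagger\gamma\Psi$.

\begin{proposition}[Turning estimate]\label{prop:turning}
Let $\Psi\in C_c^\infty$ satisfy $\|\Psi\|\leq1$ and $\|\D\Psi\|^2+\cI[\psi]\leq\eta^2$, where $0<\eta\leq1$. Then
\begin{equation}\label{eq:direction}
\int\big|j[\Psi]-|\Psi|^2\nu\big|+|\Psi|^2|n-\nu|\lesssim\eta^{1/3}.
\end{equation}
Moreover, for every Lipschitz vector field $X$ with $|X|\leq1$ and $|\nabla X|\leq\eta+\omega$,
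\begin{equation}\label{eq:turning}
\left|\int X\cdot\big(j[\Psi]\cdot\nabla\big)n\right|\lesssim\eta^{4/3}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: integral bounds.} By \eqref{eq:heat}, $\|\mu\|\lesssim1$. For every $t\geq1$,
\begin{equation*}
\int\G(z,x)\G(z,y)\,dz=\int_0^\infty t'k_{t'}(x,y)\,dt'\leq t\,\G(x,y)+\int_t^\infty t'k_{t'}(x,y)\,dt'.
\end{equation*}
Since $|\Theta(x,y)|\lesssim|\psi(x)|+|\psi(y)|$, \eqref{eq:heat} gives $\|\theta\|^2\lesssim t\eta^2+te^{-ct}$. Taking $t=C\log(2/\eta)$, we get $\|\theta\|\lesssim\eta^{8/9}$. Lemma~\ref{lem:coercive} gives $\omega\mu\lesssim(\theta\mu)^{1/2}$, and so
\begin{equation}\label{eq:integrals}
\|\omega\mu\|\lesssim\eta^{4/9},\qquad\int\theta^{3/2}\mu^{1/2}\lesssim\eta^{4/3}.
\end{equation}
It also gives, at each point,
\begin{equation}\label{eq:errors}
\omega^2\mu s+\omega^3\mu^2\lesssim\theta^{3/2}\mu^{1/2}.
\end{equation}

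Set $\Psi^\sharp\coloneqq\mathcal P\psi$. By \eqref{eq:reproduce}, $\|\Psi-\Psi^\sharp\|\lesssim\eta$. By \eqref{eq:transverse}, \eqref{eq:chiral} and Lemma~\ref{lem:background}, the integrand of \eqref{eq:direction} for $\Psi^\sharp$ is $O(\omega\mu^2)$. Together with \eqref{eq:integrals}, this proves \eqref{eq:direction}. Since $|\nabla n|\lesssim\omega$, replacing $\Psi$ by $\Psi^\sharp$ changes the integral in \eqref{eq:turning} by at most
\begin{equation*}
C\eta\|\omega\mu\|+C\eta^2\lesssim\eta^{4/3}.
\end{equation*}
It remains to prove \eqref{eq:turning} for $\Psi^\sharp$.

\emph{Step 2: comparison with the background current.} Fix $z$, an adapted frame, and the decomposition of Lemma~\ref{lem:coercive}. Then $\Psi^\sharp=c\,\sG_2+\mathcal P\hat\psi$. At $z$, \eqref{eq:chiral} gives $|\mathcal P\hat\psi|\lesssim s$ and $|(\mathcal P\hat\psi)^-|\lesssim\omega s$. By \eqref{eq:qT}, $j[\sG_2]=2q-j[\sG_1]$. Using \eqref{eq:transverse} and \eqref{eq:columns}, we find that $\mathcal E\coloneqq j[\Psi^\sharp]-2|c|^2q$ satisfies
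\begin{equation*}
|\mathcal E_3|\lesssim\mu s+\omega^2\mu^2,\qquad|\mathcal E_1|+|\mathcal E_2|\lesssim\omega(\mu s+\omega^2\mu^2).
\end{equation*}
The longitudinal component is paired with $\partial_3n=O(\omega^2)$, and the transverse ones with $\nabla n=O(\omega)$. Hence
\begin{equation}\label{eq:E}
|\mathcal E\cdot\nabla n|\lesssim\omega^2(\mu s+\omega^2\mu^2).
\end{equation}

\emph{Step 3: a smooth amplitude.} We replace $2|c|^2$ by a smooth function of $z$. Fix a mollifier $\chi\geq0$ supported in $B_1$, and define
\begin{equation*}
\rho\coloneqq\frac{\chi*\G|\psi|^2}{\chi*h}.
\end{equation*}
By Harnack's inequality, $\chi*h$ is comparable to $h$, and $|\nabla\chi*h|\lesssim h$. With $c=c(z)$ frozen, \eqref{eq:HG} gives
\begin{equation*}
\rho-2|c|^2=\frac{\chi*\G\big(|\psi|^2-2|c|^2|p|^2\big)}{\chi*h}.
\end{equation*}
Since $2|p|^2=|K\xi_1|^2+|K\xi_2|^2$, we have
\begin{equation*}
\big||\psi|^2-2|c|^2|p|^2\big|\leq2|c||K\xi_2||\hat\psi|+|\hat\psi|^2+|c|^2|K\xi_1|^2.
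\end{equation*}
The integral of the right-hand side against $\G(z,\cdot)$ is $O\big(h^{-1}(\mu s+\omega^2\mu^2)\big)$. By \eqref{eq:mean}, at $z$,
\begin{equation}\label{eq:rho}
h^2\rho\lesssim\mu^2,\qquad h^2\big(\big|\rho-2|c|^2\big|+|\nabla\rho|\big)\lesssim\mu s+\omega^2\mu^2.
\end{equation}

\emph{Step 4: integration by parts.} Combine \eqref{eq:divU}, Lemma~\ref{lem:background}, \eqref{eq:errors}, \eqref{eq:E} and \eqref{eq:rho}. This gives the frame-independent bounds
\begin{equation*}
\big|j[\Psi^\sharp]\cdot\nabla n_l-\rho\,\partial_kU_{kl}\big|+(|\nabla\rho|+\omega\rho)|U|\lesssim\theta^{3/2}\mu^{1/2},\qquad\rho|U|\lesssim\omega^2\mu^2.
\end{equation*}
Since $\int\rho X_l\partial_kU_{kl}=-\int\partial_k(\rho X_l)U_{kl}$, we conclude from \eqref{eq:integrals} that
\begin{equation*}
\left|\int X\cdot\big(j[\Psi^\sharp]\cdot\nabla\big)n\right|\lesssim\int\theta^{3/2}\mu^{1/2}+\eta\|\omega\mu\|^2\lesssim\eta^{4/3}.\qedhere
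\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:virial}]
By \eqref{eq:current}, $|\div j[\tau]|\leq2|\tau||\D\tau|$. Testing against the bounded Lipschitz function $\Phi(x,n(x))$ gives
\begin{equation}\label{eq:chain}
\left|\int j[\tau]\cdot\nabla_x\Phi(x,n)+\int\partial_v\Phi(x,n)\cdot\big(j[\tau]\cdot\nabla\big)n\right|\leq2\int\Lambda_\Phi|\tau||\D\tau|.
\end{equation}
Cover $\R^3$, with bounded overlap, by Whitney balls $B^\alpha=B_{t_\alpha}(x_\alpha)$, where $t_\alpha=d(x_\alpha)/10$. Choose $\zeta_\alpha\in C_c^\infty(B^\alpha)$ with $\sum\zeta_\alpha^2=1$ and $|\nabla\zeta_\alpha|\lesssim t_\alpha^{-1}$. Then $j[\tau]=\sum_\alpha j[\zeta_\alpha\tau]$. Set
\begin{equation*}
\mathcal M_\alpha\coloneqq\int_{B^\alpha}|\tau|^2+t_\alpha^2|\D\tau|^2,\qquad\Lambda_\alpha\coloneqq\inf_{B^\alpha}\Lambda_\Phi.
\end{equation*}
We have $\|\D(\zeta_\alpha\tau)\|^2\lesssim t_\alpha^{-2}\mathcal M_\alpha$. Since $0\in Y$ and the $g_i$ decay exponentially, $\|g_i\|_{L^2(B^\alpha)}\lesssim t_\alpha^{-1}$. By \eqref{eq:master}, the interaction $\cI$ of $\zeta_\alpha\tau$ is also $O(t_\alpha^{-2}\mathcal M_\alpha)$. So Proposition~\ref{prop:turning} applies to $\zeta_\alpha\tau/(C\mathcal M_\alpha^{1/2})$, with $\eta=\min\{1,t_\alpha^{-1}\}$.

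On $B_{2t_\alpha}(x_\alpha)$, the field $\partial_v\Phi(x,n(x))$ is bounded by $\Lambda_\alpha$, and its gradient is $O(\Lambda_\alpha(\eta+\omega))$. After a cutoff outside $B^\alpha$ and a normalisation, it is admissible in \eqref{eq:turning}. Hence $\zeta_\alpha\tau$ contributes $O(\Lambda_\alpha t_\alpha^{-4/3}\mathcal M_\alpha)$ to the second integral in \eqref{eq:chain}. By \eqref{eq:direction}, its contribution to the first integral equals
\begin{equation*}
\int\zeta_\alpha^2|\tau|^2\,\nu\cdot\nabla_x\Phi(x,\nu)+O\big(\Lambda_\alpha t_\alpha^{-4/3}\mathcal M_\alpha\big).
\end{equation*}
Summing over $\alpha$ proves the proposition.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976), 1--38.
\bibitem{AA} W. K. Allard and F. J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976), 83--97.
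\bibitem{AC} L. Ambrosio and X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000), 725--739.
\bibitem{B} M. Badran, \emph{Stable solutions in the abelian Higgs model}, arXiv:2609.11647.
\bibitem{BGH} M. Badran, M. A. M. Guaraco and A. Halavati, \emph{Integral curvature estimates and geodesic limits for stable abelian Higgs fields}, arXiv:2609.21893.
\bibitem{Br} S. B. Bradlow, \emph{Vortices in holomorphic line bundles over closed K\"ahler manifolds}, Comm. Math. Phys. 135 (1990), 1--17.
\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon and J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.
\bibitem{DHP} G. De Philippis, A. Halavati and A. Pigati, \emph{Decay of excess for the abelian Higgs model}, arXiv:2405.13953.
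\bibitem{JR} R. Jackiw and P. Rossi, \emph{Zero modes of the vortex-fermion system}, Nuclear Phys. B 190 (1981), 681--691.
\bibitem{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.
\bibitem{Man} C. Mantoulidis, \emph{Allen--Cahn min-max on surfaces}, J. Differential Geom. 117 (2021), 93--135.
\bibitem{Mi} M. J. Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. 19 (1984), 57--84.
\bibitem{Mo} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968), 291--296.
\bibitem{OA} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint, 2026.
\bibitem{PS} A. Pigati and D. Stern, \emph{Minimal submanifolds from the abelian Higgs model}, Invent. Math. 223 (2021), 1027--1095.
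\bibitem{St} D. Stuart, \emph{Dynamics of abelian Higgs vortices in the near Bogomolny regime}, Comm. Math. Phys. 159 (1994), 51--91.
\bibitem{T} C. H. Taubes, \emph{On the equivalence of the first and second order equations for gauge theories}, Comm. Math. Phys. 75 (1980), 207--227.
\bibitem{WW} K. Wang and J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019), 1044--1119.
\bibitem{W} E. J. Weinberg, \emph{Multivortex solutions of the Ginzburg--Landau equations}, Phys. Rev. D 19 (1979), 3008--3012.
\end{thebibliography}

\end{document}
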